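\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title{Bad Euler factors and conductors of hypersurfaces in polynomial time}
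\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G20 (Primary), 11G40, 11Y16, 14G22, 14Q25, 03C10 (Secondary)}
\keywords{Hypersurfaces, bad reduction, wild ramification, local $L$-factors, conductors, Berkovich line}

\begin{abstract}
Fix $n$. We give a deterministic algorithm which computes the Euler factor and the conductor exponent of a smooth hypersurface in $\PP^n$ over a number field, at any prime, in time polynomial in the size of the equation and in the residue characteristic $p$. No assumption is made on the degree, on $p$ or on the reduction. More generally, for every closed subscheme of $\PP^n$ we compute the character of the local Weil group on the alternating sum of its $\ell$-adic cohomology groups. We also find a polynomial over whose splitting field the cohomology of a given smooth hypersurface becomes semistable. The method needs no model of the variety. It integrates trace functions over the Berkovich line, one coordinate at a time, and ends with point counts over the residue field.
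\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local invariants at a prime of bad reduction}

Let $K$ be a number field, $\mathfrak p$ a prime of $K$ above $p$, and $X\subset\PP^n_K$ a smooth projective variety of dimension $d\ge1$. For a prime $\ell\neq p$ set $V_{\mathfrak p}:=H^d(X_{\bar K_{\mathfrak p}},\QQ_\ell)$. The \emph{Euler factor} and the \emph{conductor exponent} of $X$ at $\mathfrak p$ are
\[
L_{\mathfrak p}(X,T):=\det\big(1-T\Frob\mid V_{\mathfrak p}^{I_{\mathfrak p}}\big),\qquad
a_{\mathfrak p}(X):=\dim V_{\mathfrak p}-\dim V_{\mathfrak p}^{I_{\mathfrak p}}+\Sw(V_{\mathfrak p}).
\]
Here $I_{\mathfrak p}$ is the inertia group, $\Frob$ the geometric Frobenius and $\Sw$ the Swan conductor. Both invariants enter the conjectural functional equation of the $L$-function of $X$.

\begin{problem}\label{prob}
Compute $L_{\mathfrak p}(X,T)$ and $a_{\mathfrak p}(X)$ from equations for $X$.
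\end{problem}

This problem is a principal reason for computing semistable reduction. For curves, Bouw, Bruno, Wewers and Zhang \cite{BBWZ} recover the local Galois representation from a potentially semistable model and a field which resolves it. Practical ways to find these data are known for special classes of curves, see e.g.\ \cite{BW}, \cite{DDMM}. Stern and Wewers \cite{SW} look for GIT-semistable models of hypersurfaces by minimizing a function on a Bruhat--Tits building, and \cite{SSW} uses this for plane quartics with non-hyperelliptic reduction. As \cite{SW} explains, the main obstacle is to find the right field extension when the ramification is wild.

In higher dimension much less is known. A GIT-semistable model can be very singular, and does not give direct access to the cohomology. \'Etale cohomology with finite coefficients is computable (\cite{PTvL}, \cite{MO}), but these results come without complexity bounds. In practice the bad factors are often guessed and then tested against the conjectural functional equation (\cite{Do}). We know of no earlier solution of Problem \ref{prob} with a bound on the running time which covers all smooth hypersurfaces of some dimension $d\geq2$.

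The input of our algorithms consists of the minimal polynomial of a generator $\alpha$ of $K$, generators $p,\pi(\alpha)$ of $\mathfrak p$, and equations for $X$ over $\ZZ[\alpha]$. Polynomials are written densely and integers in binary.

\begin{theorem}\label{thm:main}
Fix $n$. Let $X\subset\PP^n_K$ be a smooth complete intersection, or a smooth geometrically connected surface with $b_1=0$. Then $L_{\mathfrak p}(X,T)$ and $a_{\mathfrak p}(X)$ can be computed deterministically, in time polynomial in $p$ and in the size of the input.
\end{theorem}

This applies to all smooth hypersurfaces in $\PP^n$, and to K3 surfaces, including at $p=2$. The bound has the same shape as that of Lauder and Wan \cite{LW} for zeta functions over finite fields, which settles the case of a smooth special fiber.

\subsection{The character of the Weil group}

Theorem \ref{thm:main} comes from a result on arbitrary varieties. Let $C:=\bar\QQ_p$, with residue field $k$. Let $W$ be the Weil group of $\QQ_p$ and $I\subset W$ the inertia group. An element $\sigma\in W$ has \emph{degree} $j$ if it acts on $k$ by $z\mapsto z^{p^j}$. If $X$ is separated and of finite type over a subfield of $C$ fixed by $\sigma$, we set
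\[
\tau(X,\sigma):=\sum_i(-1)^i\Tr\big(\sigma^{-1}\mid H^i_c(X_C,\QQ_\ell)\big).
\]
For $X$ over $K$ we write $X_{\mathfrak p}$ for $X\otimes_KK_{\mathfrak p}$, regarded as a scheme over $\QQ_p$.

The image of inertia on the semisimplified cohomology can have exponential order, so we cannot tabulate the values of $\tau$. We describe it by a function on pairs of roots of one polynomial.

\begin{theorem}\label{thm:character}
Fix $n$, and let $X\subset\PP^n_K$ be a closed subscheme. There are a squarefree polynomial $\Psi\in\ZZ[y]$ and Galois invariant functions $M_j$, $j\in\ZZ$, from the pairs of roots of $\Psi$ in $C$ to $\QQ$, such that
\begin{equation}\label{eq:character}
\tau(X_{\mathfrak p},\sigma)=\sum_{\Psi(y)=0}M_{\deg\sigma}(y,\sigma y)\qquad\text{for all }\sigma\in W.
\end{equation}
One can compute $\Psi$ in time polynomial in the size of the input, and $M_j$ in time polynomial in $p$, $|j|$ and the size of the input.
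\end{theorem}

In particular we recover the theorem of Ochiai \cite{Oc} that $\tau$ does not depend on $\ell$. We also obtain an answer, on the level of cohomology and in every dimension, to the question of the right field extension.

\begin{corollary}\label{cor:field}
For $X$ as in Theorem \ref{thm:main} one can compute, in time polynomial in the size of the input (and so in $\log p$), a polynomial in $\ZZ[y]$ such that the inertia group of its splitting field over $K_{\mathfrak p}$ acts unipotently on the cohomology of $X$.
\end{corollary}

\begin{remark}
These are results about complexity. The exponents are very large, and the algorithm is not practical as it stands. It does not construct the hypersurface models sought in \cite{SW}, and we make no claim about root numbers. The hypothesis on $X$ in Theorem \ref{thm:main} serves only to isolate $H^d$ in the alternating sum and to ensure that the weight-monodromy conjecture holds.
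\end{remark}

\subsection{Integrating one coordinate at a time}

Let $\sigma$ have positive degree and fixed field $F$, and let $X\to\AA^1$ be a coordinate. In \S\ref{sec:line} we express $\tau(X,\sigma)$ in terms of the function $c\mapsto\tau(X_c,\sigma)$ on $F$, as a finite sum over a tree in the Berkovich line. In \S\ref{sec:counting} we define a class of \emph{counting functions} and show that it is closed under this integration, effectively and uniformly in parameters. The algorithmic tool is a quantifier elimination for $C$ which runs in polynomial time for a fixed number of variables (\S\ref{sec:definable}). After $n$ integrations only point counts over $k$ remain. We evaluate them in \S\ref{sec:residue} and finish the proofs in \S\ref{sec:proofs}.

Two features deal with wild ramification. First, a counting function involves only pairs $(y,\sigma y)$. Galois closures, which have exponential degree, occur in the proofs but never in the algorithm. Second, the vertices of the tree are not determined by branch points. We find them by their rigidity: a residue curve of positive genus occurs over only finitely many discs, and occurring finitely often is a first order condition.

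The idea of computing such traces by a Fubini theorem for definable sets is due to Hrushovski--Kazhdan \cite{HK} and Hrushovski--Loeser \cite{HL}, in residue characteristic zero. The use of elements of positive degree to determine a Weil representation appears in \cite{DD} and \cite{BBWZ}. Our elimination is modelled on sign determination over the reals \cite{BKR} and uses Newton polygons in the manner of \cite{KLP}. The final count is a variant of Dwork's trace formula in the form given by Harvey \cite{Ha}.

\section{Definable sets}\label{sec:definable}

\subsection{Definitions and conventions}

Let $v$ be the valuation of $C$, with $v(p)=1$. A bar denotes the residue in $\PP^1(k)$. `Almost all' means all but finitely many. Discs have centers in $C$ and radii in $|C^\times|$.

We use Berkovich curves over the completion of $C$; see \cite{BPR} and \cite[\S\S4,5]{ABBR} for the following facts. The points of type 2 of the line are the closed discs $x$. The directions at $x$ are its residue discs and the \emph{upward} direction, towards $\infty$. On any smooth projective curve, the directions at a point $\xi$ of type 2 are the $k$-points of its residue curve, and each is represented by arbitrarily small open annuli.

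A finite map induces finite maps of residue curves. Their degrees are the local degrees $\deg(\xi/x)$ at points, and their ramification indices are the local degrees $\deg(\varepsilon/\delta)$ along directions. The reduction $\tilde h_\xi$ of a rational function $h$ is nonconstant for only finitely many $\xi$, namely the preimages of the Gauss point. On each connected component of the complement of these points, $\bar h$ is constant. Finally, for a finite map to the line, the preimage of every sufficiently large finite subtree is a skeleton (simultaneous semistable reduction).

\begin{definition}
Let $\cP\subset\ZZ[b_1,\dots,b_m]$ be a finite list containing $0$. The \emph{$\cP$-pattern} of $b\in C^m$ is the set of pairs $(f,g)\in\cP^2$ with $v(f(b))\le v(g(b))$. A \emph{step function} is a function $C^m\to\QQ$ which depends only on the $\cP$-pattern, for some $\cP$. It is given by $\cP$ and a table of its values on the patterns that occur. A set is \emph{definable} if its indicator function is a step function.
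\end{definition}

We represent elements of $k$ by their lifts, elements of the value group by elements of $C^\times$, and discs by pairs $(a,\rho)$, where $a$ is a center and $|\rho|$ the radius. So we may speak of step functions of such objects, too. They are invariant under $W$.

Throughout, \emph{polynomial time} refers to a fixed number of variables. The number of variables of an output will depend only on that of the input.

\subsection{Eliminating a variable}

Let $\cP\subset\ZZ[b,y]$, where $y$ is a single variable, and assume $0,1,p,y\in\cP$. Choose the least integer $N>1+\sum_{0\ne f\in\cP}\deg_yf$ prime to $p$. The \emph{test polynomials} are the elements of $\cP$ and the polynomials $(f_1f_2)^N-(f_3f_4)^N$ with $f_i\in\cP$.

\begin{lemma}\label{lem:test}
Let $b\in C^m$. Every $\cP$-pattern which occurs on $\{b\}\times C$ occurs at a root of some test polynomial $T$ with $T(b,\cdot)\ne0$.
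\end{lemma}

\begin{proof}
Substitute $b$ and discard the $f\in\cP$ which become zero. Let $y_0\in C$. We may assume that no remaining $f$ vanishes at $y_0$. Let $B$ be the set of points of the Berkovich line where some quotient $f_1f_2/f_3f_4$ has nonconstant reduction. It is finite and nonempty. Let $U$ be the component of its complement which contains $y_0$. The valuation of each of these quotients has constant sign on $U$.

Among the quotients $r=f/g$ with $v(r(y_0))>0$, choose $r_0$ with the smallest value. Then $0<v(r_0)\le v(r)$ on $U$ for all such $r$, including $r=p$. So $r_0$ has neither zeros nor poles on $U$. By the maximum principle, $v(r_0)>0$ at some boundary point $x\in B$ of $U$. By continuity, $x$ has the same pattern as $y_0$.

Let $h=f_1f_2/f_3f_4$ have nonconstant reduction at $x$. Fewer than $N$ directions at $x$ contain $\infty$ or a zero of some $f$. Hence there is an $N$th root of unity $\zeta$ such that $\tilde h_x$ takes the value $\bar\zeta$ at a residue disc $D$ containing no such zero. All points of $D$ have the pattern of $x$, and one of them satisfies $h=\zeta$.
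\end{proof}

\begin{proposition}\label{prop:QE}
From $\cP$ one can compute in polynomial time a list $\cQ\subset\ZZ[b]$ with the following property. From the $\cQ$-pattern of $b$ one can compute in polynomial time which $\cP$-patterns occur on $\{b\}\times C$, and at how many points.
\end{proposition}

\begin{proof}
A pattern which occurs at all occurs finitely often if and only if it prescribes the vanishing of some $f(b,\cdot)\neq0$; otherwise it defines an open set. By Lemma \ref{lem:test} it suffices to find the patterns at the roots of a test polynomial $T$. We put its coefficients into $\cQ$ and treat each truncation of $T$ separately. So we may assume that its leading coefficient does not vanish at $b$.

Let $y_1,\dots,y_\nu$ be the roots, with multiplicity. Let $f_1,\dots,f_r$ be the elements of $\cP$ and the derivatives of $T$. It suffices to find the multiset of patterns of this list at the $y_i$, since these patterns also give the multiplicities.

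Let $\epsilon$ be an indeterminate and extend $v$ to $C(\epsilon)$ so that $v(\epsilon)>\QQ$. The pattern at $y_i$ is determined by the order of the entries of
\[
w_i:=\big(v(f_l(b,y_i)+\epsilon)\big)_{l=1,\dots,r},
\]
all of which are finite. For $g\in\ZZ[b,y,\epsilon]$, the multiset $\Val(g)$ of the values $v(g(b,y_i,\epsilon))$ is read off from the Newton polygon of $\operatorname{Res}_y(T,Z-g)$. We have to match these values for different $g$.

Choose a prime $\ell'>r\nu^2$ of polynomial size, and set
\[
g_e:=\prod_{l=1}^r(f_l+\epsilon)^{(e^l\bmod\ell')},\qquad 1\le e<\ell'.
\]
Any $r$ of the exponent vectors are linearly independent, as their determinant is nonzero modulo $\ell'$. So a nonzero difference $w_i-w_{i'}$ is orthogonal to fewer than $r$ of them. Hence for some $e$ the valuation of $g_e$ at $y_i$ determines $w_i$.

Values $\beta\in\Val(g_e)$ and $\beta'\in\Val(f_l+\epsilon)$ are attained at a common root if and only if
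\[
\beta+c\beta'\in\Val\big(g_e(f_l+\epsilon)^c\big)\qquad\text{for }c=0,\dots,\nu.
\]
Indeed, two of these $\nu+1$ values must come from the same root. This criterion allows us to recognize a suitable $e$, and then to find the multiset of the $w_i$ together with the order of their entries.

All decisions above belong to a list, independent of $b$, of polynomially many comparisons. Each compares two integral combinations, with polynomially bounded coefficients, of a bounded number of valuations of coefficients of the resultants. So it has the form $v(G)\le v(G')$ with $G,G'\in\ZZ[b,\epsilon]$ of polynomial size. We put the coefficients of all $G,G'$ with respect to $\epsilon$ into $\cQ$.
\end{proof}

\begin{corollary}\label{cor:QE}
The following can be done in polynomial time.
\begin{enumerate}[(i)]
\item List the $\cP$-patterns that occur, and perform arithmetic and Boolean operations on lists of step functions and definable sets.
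\item Eliminate a quantifier.
\item Given a step function $\lambda(b,y)$ with finite support in $y\in C^r$ for every $b$, compute the step function $\sum_y\lambda(b,y)$.
\item Given a definable family $A_b\subset C^r$, compute a definable family of finite subsets $A'_b\subset A_b$ which are nonempty whenever $A_b$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
The patterns are listed by induction on the number of variables, starting from a list of integers. Operations are performed on the table of the union of the given lists. Part (ii), and (iii) for $r=1$, follow from Proposition \ref{prop:QE}. For (iv) with $r=1$ intersect $A_b$ with the roots of the nonzero test polynomials. The cases $r>1$ follow by iteration.
\end{proof}

Thus any definition with a bounded number of variables, quantifiers and finite sums yields a step function in polynomial time. Finite definable subsets of $C^r$ have polynomially bounded cardinality. We may also use the condition that a definable set is finite. A subset of the value group is finite if and only if it contains no interval. A subset $Z\subset k$ is finite or cofinite, so it is finite if and only if $Z+Z\ne k$. For tuples we use the projections.

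\subsection{Sets of discs}

\begin{lemma}\label{lem:discs}
Let $\cD_b$ be a definable family of sets of discs.
\begin{enumerate}[(i)]
\item Suppose the discs are closed. Then $\cD_b$ is finite if and only if $\operatorname{diam}(x\cup x')$ takes finitely many values for $x,x'\in\cD_b$. So finiteness is a definable condition.
\item Suppose the discs are closed and all $\cD_b$ are finite. Then one can compute a definable family of finite sets of pairs $(a,\rho)$ representing all members of $\cD_b$.
\item Suppose the discs are open, and that $\cD_b$ contains only finitely many residue discs of each closed disc. Then one can compute a definable family of finite sets $S_b\subset C$ meeting every member of $\cD_b$.
\end{enumerate}
The computations take polynomial time.
\end{lemma}

\begin{proof}
Write the defining polynomials as $f=\sum_if_i(b,a)\rho^i$, and let $S_b$ be the set of roots of the nonzero $f_i(b,\cdot)$. Membership of a disc depends only on its radius and on the values $v(f_i(b,a))$, because we may choose $\rho$ so that no cancellation occurs.

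If an open disc misses $S_b$, these values are the same as for almost all other residue discs of the same closed disc. This proves (iii). If a closed disc in $\cD_b$ misses $S_b$, then so does a slightly larger disc, and all its subdiscs of the original radius lie in $\cD_b$. This gives infinitely many diameters. Part (i) follows, and in (ii) we may take $a\in S_b$. Moreover, in (ii) the radius must satisfy an equation $v(f_i\rho^i)=v(g_l\rho^l)<\infty$ with $i\ne l$; otherwise the pattern would not change for nearby radii. So we may take $\rho$ among the roots of the nonzero polynomials $f_i\rho^i-g_l\rho^l$.
\end{proof}

We also need two facts without any bound on complexity. They follow from quantifier elimination in the language with sorts for $C$, $k$ and the value group \cite[Theorem 2.1.1]{HHM}, and they hold with parameters from $C$.
\begin{enumerate}
\item[(Q1)] If $\lambda(\theta,z)$ is a step function on $C^r\times k^s$, then $\lambda(\theta,\cdot)$ is constructible. It depends only on the pattern of a finite list of polynomials at $\theta$ and on the residues of their quotients.
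\item[(Q2)] A definable subset of $k^s\times v(C^\times)$ is a finite union of products.
\end{enumerate}

\begin{lemma}\label{lem:rigid}
Let $\lambda(\theta,z)$ be as in (Q1), and let $\cD_\theta$ be a definable family of finite sets of closed discs, both possibly with parameters. If $\cD_\theta$ depends only on the function $\lambda(\theta,\cdot)$, then $\bigcup_\theta\cD_\theta$ is finite.
\end{lemma}

\begin{proof}
By (Q1), after fixing a pattern, $\cD_\theta$ depends only on a definable tuple $c(\theta)$ in $k$. Consider the triples formed by $c(\theta)$, $c(\theta')$ and $\operatorname{diam}(x\cup x')$, where $x\in\cD_\theta$ and $x'\in\cD_{\theta'}$. They form a definable set with finite fibers over the first two entries. By (Q2) only finitely many diameters occur. Now apply Lemma \ref{lem:discs} (i).
\end{proof}

\section{A trace formula on the Berkovich line}\label{sec:line}

In this section we fix $\sigma\in W$ of degree $j\geq1$, and set $q:=p^j$ and $F:=C^\sigma$. The closed group generated by $\sigma$ is isomorphic to $\hat\ZZ$ and acts faithfully on $k$. Therefore $F$ has residue field $\FF_q$, and $C/F$ is unramified. In particular $v(F^\times)=\QQ$. For a set on which $\sigma$ acts, a superscript $\sigma$ denotes the fixed points.

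\subsection{Kernels and adapted trees}

Let $Y$ be a smooth projective curve over $F$, not necessarily connected, with a finite map $t:Y\to\PP^1$. Let $R$ be the normalization of $Y\times_{\PP^1}Y$, with projections $p_1,p_2$.

A \emph{kernel} is a $\QQ$-valued function $\kappa$, defined on almost all of $R(C)$, which is constant on each component of the complement in $R^{\rm an}$ of finitely many $C$-points and points of type 2. It \emph{represents} a function $\varphi:F\to\QQ$ if
\begin{equation}\label{eq:represents}
\varphi(c)=\sum_{t(Q)=c}\kappa(Q,\sigma Q)
\end{equation}
for almost all $c\in F$.

A kernel has a well defined value $\kappa(\omega)$ on every direction $\omega$ at a point of type 2. Call a point or direction $\omega$ of $R^{\rm an}$ \emph{matched} if $\sigma p_1\omega=p_2\omega$. Its image in the line is then fixed by $\sigma$. For a $\sigma$-fixed direction $\delta$ on the line, and a $\sigma$-fixed closed disc $x$ over which $\kappa$ is locally constant, set
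\[
A(\delta):=\sum_{\omega\text{ matched over }\delta}\deg(\omega/p_1\omega)\,\kappa(\omega),\qquad
B(x):=\sum_{\zeta\text{ matched over }x}\deg(\zeta/p_1\zeta)\,\kappa(\zeta).
\]
If $\delta$ is a direction at $x$, then $A(\delta)=B(x')$ for all $x'$ sufficiently close to $x$ on the path in direction $\delta$.

\begin{definition}
Let $S\subset C$ be finite, nonempty and $\sigma$-stable, and let $\Gamma$ be the tree spanned by $S\cup\{\infty\}$. Let $\Sigma\subset\Gamma$ be a finite, nonempty, $\sigma$-stable set of points of type 2 containing all points of valency $\geq3$. The pair $(S,\Sigma)$ is \emph{adapted} if the following holds.
\begin{enumerate}
\item[(A1)] Over every $c\in C\smallsetminus S$ the map $t$ is \'etale and $\kappa$ is defined and locally constant. If $c\in F\smallsetminus S$ then \eqref{eq:represents} holds.
\item[(A2)] The kernel is locally constant at the points above every closed disc $x\notin\Sigma$.
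\item[(A3)] Every point of $Y^{\rm an}$ above a closed disc $x\notin\Sigma$ has genus zero. It has only one direction above the upward direction and, if $x\in\Gamma$, only one above the downward direction along $\Gamma$.
\end{enumerate}
\end{definition}

By simultaneous semistable reduction, adapted pairs exist, and they can be chosen to contain any given finite set of $C$-points and closed discs. Let $\Sigma_{\rm mid}$ be the set of midpoints of the edges of $\Gamma$ joining two points of $\Sigma$. For $x\in\Gamma^\sigma$ of type 2 put
\[
E(x):=\sum_\delta A(\delta),
\]
where $\delta$ runs over the $\sigma$-fixed residue discs of $x$ which miss $S$.

\begin{theorem}\label{thm:line}
Let $X\to\AA^1_F$ be separated and of finite type. Suppose that $\varphi(c):=\tau(X_c,\sigma)$ is represented by a kernel, and let $(S,\Sigma)$ be adapted. Then
\begin{equation}\label{eq:line}
\tau(X,\sigma)=\sum_{a\in S^\sigma}\varphi(a)+\sum_{x\in\Sigma^\sigma}E(x)-\sum_{x\in\Sigma_{\rm mid}^\sigma}E(x).
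\end{equation}
\end{theorem}

The pair $(S,\Sigma)$ has to be adapted only to the kernel. We need no information on the monodromy of the family $X\to\AA^1$.

\subsection{Independence of the tree}

For a $\sigma$-fixed closed disc $x$, let $T(x)$ be the sum of $A(\delta)$ over all $\sigma$-fixed directions at $x$.

\begin{lemma}\label{lem:local}
Let $x\notin\Sigma$ be fixed by $\sigma$. Then $A(\delta)=B(x)$ for the directions $\delta$ named in (A3), and $T(x)=(q+1)B(x)$.
\end{lemma}

\begin{proof}
A matched direction is based at a matched point. Fix a matched point $\zeta$ above $x$, and put $\xi:=p_1\zeta$ and $\nu:=\deg(\zeta/\xi)$. By (A2) we have $\kappa(\omega)=\kappa(\zeta)$ for all directions $\omega$ at $\zeta$. If $\delta$ is as in (A3), then all $\omega$ at $\zeta$ above $\delta$ are matched, and their degrees over $Y$ add up to $\nu$. This proves the first claim.

Choose a coordinate on the residue curve of $\xi$, which is $\PP^1_k$, and transport it to $\sigma\xi$ by $\sigma$. Then $p_1,p_2$ give functions $s_1,s_2$ on the residue curve of $\zeta$. Both have degree $\nu$, because $\deg(\xi/x)=\deg(\sigma\xi/x)$. The matched directions are the points where $s_1^q=s_2$ in $\PP^1$. This equation defines a divisor of degree $(q+1)\nu$.

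At a matched $\omega$ the directions $p_1\omega$ and $p_2\omega=\sigma p_1\omega$ have the same degree over the line. So $s_1$ and $s_2$ have the same ramification index $e=\deg(\omega/p_1\omega)$. Since $qe>e$, the divisor has multiplicity $e$ at $\omega$. Hence $\zeta$ contributes $(q+1)\nu\kappa(\zeta)$ to $T(x)$.
\end{proof}

\begin{lemma}\label{lem:independence}
The right hand side of \eqref{eq:line} does not change if $(S,\Sigma)$ is replaced by a larger adapted pair.
\end{lemma}

\begin{proof}
Along an edge $e$ fixed by $\sigma$, the function $B$ can jump only at finitely many points of type 2. By Lemma \ref{lem:local} it has a constant value $B(e)$, and $E(x)=(q-1)B(e)$ for $x$ inside $e$. Let $e_a$ be the edge ending in $a\in S\cup\{\infty\}$, and $\delta_x$ the upward direction at $x$. For $x\in\Sigma^\sigma$ we have $E(x)=T(x)-\sum_eB(e)$, the sum being over the fixed edges at $x$. Every fixed edge other than the $e_a$ with $a\in S$ is the upward edge of a unique $x\in\Sigma^\sigma$. So the right hand side of \eqref{eq:line} equals
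\[
qB(e_\infty)+\sum_{a\in S^\sigma}\big(\varphi(a)-B(e_a)\big)+\sum_{x\in\Sigma^\sigma}\big(T(x)-(q+1)A(\delta_x)\big).
\]
Each term is independent of the tree. When the pair is enlarged, the terms for the new points $a$ vanish by (A1), because $t$ splits over a small disc around $a$. The terms for the new $x$ vanish by Lemma \ref{lem:local}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:line}}

Let $\cF^i$ be the higher direct images with compact support of $\QQ_\ell$ under $X\to\AA^1$. On an open set where they are lisse, choose lattices in them. Let $V\to\PP^1_C$ be a connected cover with group $G$, such that $C(V)/F(t)$ is Galois, $V$ dominates all components of $Y_C$, and the lattices become constant modulo $\ell^2$ on $V$.

By Lemma \ref{lem:independence} we may enlarge $(S,\Sigma)$. So we may assume that the $\cF^i$ are lisse and $V$ is \'etale over $U:=\AA^1\smallsetminus S$. We may also assume that the preimages of $\Gamma$ and $\Sigma$ are the skeleton and the vertices of a semistable model of $V$, marked by the points outside $V_U$.

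Let $\mathcal G$ be the set of the $|G|$ automorphisms of $C(V)$ which extend $\sigma$ and fix $t$. Then
\begin{equation}\label{eq:average}
\tau(X,\sigma)-\sum_{a\in S^\sigma}\varphi(a)=\frac1{|G|}\sum_{\gamma\in\mathcal G}\sum_i(-1)^i\Tr\big(\gamma^{-1}\mid R\Gamma_c(V_U,\cF^i)\big).
\end{equation}
Each $\gamma$ defines an $F$-form of $V\to\PP^1$, whose $F$-points are the fixed points of $\gamma$. As $C/F$ is unramified, the semistable model descends to the ring of integers of $F$. All data then descend to a finite extension of $\QQ_p$ inside $F$ with residue field $\FF_q$. By the Grothendieck trace formula, the trace of $\gamma^{-1}$ is the sum of its traces on the nearby cycles of $\cF=\cF^i$, extended by zero, at the $\FF_q$-points of the special fiber.

Modulo each power of $\ell$, the sheaf $\cF$ on $V_U$ is geometrically an iterated extension of constant sheaves. So the nearby cycles follow from the case of constant coefficients (\cite[Exp.\ XIII, XV]{SGA7}). There are three cases.
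\begin{itemize}
\item At the specialization of a marked point they vanish.
\item Any other smooth $\FF_q$-point lifts to an $F$-point $P$. The stalk is $\cF_P$, for every such $P$.
\item At a node the two branches are fixed, because $\gamma$ preserves the upward direction. The annulus has $F$-points $P$, since $v(F^\times)=\QQ$. The stalk is $R\Gamma(\ZZ_\ell(1),\cF_P)$. A generator of $\ZZ_\ell(1)$ acts trivially modulo $\ell^2$ and is conjugate to its $q$th power, so it acts unipotently. Its logarithm identifies the stalk with a complex $\cF_P\to\cF_P(-1)$. The trace is $(1-q)\Tr(\gamma^{-1}\mid\cF_P)$, for every such $P$.
\end{itemize}
Thus $\varphi\circ t$ is constant on the $\gamma$-fixed points of each of these discs and annuli. The term of $\gamma$ in \eqref{eq:average} is the sum of these constants, with weight $1$ for a disc and $1-q$ for an annulus.

Let $\delta$ be a $\sigma$-fixed direction at a point of $\Sigma$, which either leaves $\Gamma$ or leads to another point of $\Sigma$. There are exactly $|G|$ pairs $(\tilde\delta,\gamma)$ such that $\tilde\delta$ is a direction on $V$ above $\delta$ and $\gamma\in\mathcal G$ fixes $\tilde\delta$. We claim that the average of the above constants over these pairs is $A(\delta)$. Then \eqref{eq:average} equals $\sum_{x\in\Sigma^\sigma}E(x)+(1-q)\sum_eB(e)$, where $e$ runs over the fixed bounded edges. This is \eqref{eq:line}.

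To prove the claim, fix $\tilde\delta$, with stabilizer $H\subset G$. Let $\mathcal E$ be the set of maps $\iota:V\to Y_C$ over the line, on which $\gamma$ acts by $\gamma\iota:=\sigma\circ\iota\circ\gamma^{-1}$. The directions of $Y$ (resp.\ $R$) above $\delta$ are the $H$-orbits on $\mathcal E$ (resp.\ $\mathcal E^2$), and the degree over $\delta$ is the size of the orbit. Write $\omega(\iota,\iota')$ for the direction given by a pair. Evaluating \eqref{eq:represents} at the image of a $\gamma$-fixed point in a small annulus representing $\tilde\delta$, we find that the constant is $\sum_\iota\kappa(\omega(\iota,\gamma\iota))$. The $\gamma$ fixing $\tilde\delta$ form a coset of $H$. As $\gamma$ runs over this coset, $\gamma\iota$ is equidistributed in the orbit corresponding to $\sigma\iota(\tilde\delta)$. So the average is
\[
\sum_{\omega(\iota,\iota')\text{ matched}}\frac{\kappa(\omega(\iota,\iota'))}{|H\iota|}=A(\delta),
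\]
where the sum is over pairs $(\iota,\iota')$. This proves the theorem.\qed

\section{Counting functions}\label{sec:counting}

We now make Theorem \ref{thm:line} effective, uniformly in $\sigma$ and in parameters.

\subsection{Definition and main result}

\begin{definition}
A \emph{counting datum} on $C^m$ is a step function $\lambda(b,y,y',z,w,w')$, where $b\in C^m$, $y,y'\in C^r$, $z\in k^s$ and $w,w'\in k^{s'}$, with the following properties.
\begin{enumerate}
\item[(F1)] For each $b$, only finitely many $(y,y')$ occur in the support.
\item[(F2)] For each $(b,z)$, only finitely many $(w,w')$ occur in the support.
\end{enumerate}
For $\sigma$, $q$ and $F$ as in \S\ref{sec:line} and $b\in F^m$, its \emph{counting function} is
\[
\varphi_\lambda(\sigma,b):=\sum_{y\in C^r}\ \sum_{z\in\FF_q^s}\ \sum_{w\in k^{s'}}\lambda(b,y,\sigma y,z,w,w^q).
\]
\end{definition}

\begin{remark}\label{rem:operations}
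\begin{enumerate}[(i)]
\item Linear combinations of counting functions are counting functions: pad the tuples with zeros and combine the data.
\item If $S_b$ is a definable family of finite sets, then $\sum_{a\in S_b^\sigma}\varphi_\lambda(\sigma,b,a)$ is a counting function. Append $a$ to $y$ and $a'$ to $y'$, and require $a=a'\in S_b$.
\item We may always assume $r=1$. Choose the least integer $e\geq1$ such that $y\mapsto\sum_ie^iy_i$ is injective on the finite set of all $y$ and $y'$ in the support above $b$. This $e$ is a polynomially bounded step function of $b$, and the linear form commutes with $\sigma$.
\end{enumerate}
\end{remark}

\begin{theorem}\label{thm:family}
Fix $m$ and $n$. Given a closed subscheme $X\subset\AA^m_\ZZ\times\AA^n_\ZZ$ and a prime $p$, one can compute in polynomial time a counting datum $\lambda$ such that
\[
\tau(X_b,\sigma)=\varphi_\lambda(\sigma,b)
\]
for all $\sigma\in W$ of positive degree and all $b\in C^m$ fixed by $\sigma$.
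\end{theorem}

The proof is by induction on $n$ and fills the rest of this section. For $n=0$ take the indicator function of $X$. For the inductive step let $t$ be the first coordinate on $\AA^n$. We are given a datum $\lambda(b,t,y,y',z,w,w')$, with $r=1$, for the fibers $X_{b,t}$. We have to write the right hand side of \eqref{eq:line} as a counting function of $b$.

From now on we suppress $b$. `Definable' means that a description, uniform in $b$, is computed in polynomial time. Every definition below uses a bounded number of variables and does not refer to $\sigma$, so Corollary \ref{cor:QE} applies.

\subsection{The curve and a family of functions on it}

Every $y$ or $y'$ in the support above $t$ is a root of one of finitely many explicit nonzero polynomials in $(t,y)$. Take their product, together with $y$, and pass to the squarefree part over $C(t)$ by subresultants. Make it monic by rescaling $y$ with its leading coefficient. This requires only a partition of the $b$-space into polynomially many definable pieces, which we treat separately.

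So we may assume that we have $H(t,y)$, monic of degree $\nu\ge1$ in $y$, and $\Delta(t)\ne0$, both with coefficients in $\ZZ[b]$, with the following property. Where $\Delta(t)\ne0$, the polynomial $H(t,\cdot)$ is separable and vanishes at all $y,y'$ in the support. Let $Y^\circ$ be the curve $H=0$, $\Delta\ne0$, and let $Y$ be its smooth compactification. Put $R^\circ:=Y^\circ\times_{\AA^1}Y^\circ\subset R$.

For $\mathbf r=(t,y,y')\in R^\circ(C)$ let $\Lambda(\mathbf r)$ be the function $\lambda(\mathbf r,\cdot)$ of $(z,w,w')$. By (Q1), $\Lambda$ is constant on the components of the complement of finitely many $C$-points and points of type 2. So if $\sigma$ fixes $b$, then
\begin{equation}\label{eq:kernel}
\kappa(\mathbf r):=\sum_{z\in\FF_q^s}\sum_w\Lambda(\mathbf r)(z,w,w^q)
\end{equation}
is a kernel, and it represents $t\mapsto\tau(X_{b,t},\sigma)$.

\begin{lemma}\label{lem:functions}
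There is a definable family of rational functions $h_{P,i}$ on $Y$, indexed by $P\in Y^\circ(C)$ and an integer $i$, such that $h_{P,i}$ has no pole outside $P$, and for each $P$ some $h_{P,i}$ has a pole at $P$.
\end{lemma}

\begin{proof}
Let $D:=\deg_tH$ and $M:=D\nu^2+\nu+1$. Let $G$ run over the span of the monomials $t^ay^c$ with $c<\nu$ and $a+Dc\le M$. This space has dimension at least $\nu M-D\nu^2$. As $y/t^D$ is regular above $\infty$, so is $G/(t-t_P)^M$. The latter function has no pole outside $P=(t_P,y_P)$ if and only if
\[
(y-y_P)^MG\in\big(H,(t-t_P)^M\big).
\]
This is a linear system of rank at most $(\nu-1)M$, whose entries are polynomials in $(b,P)$. Its solution space has dimension $>\nu$, so not all solutions give locally constant functions. We let the $h_{P,i}$ correspond to a basis.

It remains to choose the basis definably. By \cite{Mu}, the rank of a matrix is determined by the vanishing of polynomially many polynomials in its entries, namely the coefficients of one characteristic polynomial. So the rank of any given submatrix is a step function of $(b,P)$. The lexicographically first maximal independent sets of rows and of columns are determined by polynomially many such ranks. By Corollary \ref{cor:QE} (i) there are polynomially many cases, and in each case Cramer's rule gives a basis.
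\end{proof}

Let $\mathcal H$ be the family of functions $(h_{P,i}-\beta_0)/\beta_1$, with $\beta_0\in C$ and $\beta_1\in C^\times$. A \emph{coordinate} on a closed disc $x$ is a function $u=(t-a)/\rho$, where $(a,\rho)$ represents $x$.

\begin{lemma}\label{lem:separate}
Let $u$ be a coordinate on $x$, and let $\xi\in Y^{\rm an}$ lie above $x$. There is $h\in\mathcal H$ whose reduction is nonconstant at $\xi$ and constant at the other points above $x$, such that $(\tilde u,\tilde h)$ is generically injective on the residue curve of $\xi$.
\end{lemma}

\begin{proof}
For almost all directions $\varepsilon$ at $\xi$ the following holds: the corresponding component $U$ of $Y^{\rm an}\smallsetminus\{\xi\}$ is an open disc mapping into a residue disc of $x$, and the separable part of $\tilde u$ is unramified at $\varepsilon$. Choose such an $\varepsilon$, a point $P\in U\cap Y^\circ(C)$, and $h\in\mathcal H$ with a pole at $P$. By the choice of $\beta_0,\beta_1$ we arrange that $h$ maps $\xi$ to the Gauss point.

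On the component of $Y$ containing $P$, the maximum principle gives $|h|\le1$ outside $U$. On the other components $h$ is constant. A nonconstant reduction has a pole. So $\tilde h$ is constant at the other points above $x$, and $\varepsilon$ is the only pole of $\tilde h_\xi$. Therefore the map from the residue curve to the normalization of its image under $(\tilde u,\tilde h)$ is totally ramified at $\varepsilon$. Its separable part is unramified there, because $\tilde u$ factors through the map. Hence the map is purely inseparable.
\end{proof}

\subsection{Classes and charts}

Our next aim is a definable description of directions and residue curves. Let $D$ be an open disc and $Y_D^\circ\subset Y^\circ(C)$ its preimage. Consider those $h\in\mathcal H$ with $t_P\notin D$ for which $\bar h$ takes only finitely many values on $Y_D^\circ$. Call two points of $Y^\circ_D$ equivalent if all these $\bar h$ agree on them. We call the equivalence classes the \emph{classes over $D$}.

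Such an $h$ maps no point above $D$ to the Gauss point. So $\bar h$ is constant on each connected component of $t^{-1}(D)$. Each component surjects onto $D$, and contains at least one direction above the direction defined by $D$. It follows that
\begin{equation}\label{eq:classes}
\#\{\text{classes}\}\le\#\{\text{components}\}\le\#\{\text{directions}\}\le n_x,
\end{equation}
where $D$ is a residue disc of $x$, and $n_x$ is the sum of the separable degrees of the residue curves above $x$. By Lemma \ref{lem:separate}, equality holds throughout for almost all residue discs of $x$.

We call $D$ \emph{good} if equality holds throughout. Then we identify classes, components and directions. The number of classes is a step function of $D$: sum, over one fiber of $t$ in $Y_D^\circ$, the reciprocal of the number of equivalent points in that fiber. The disc $D$ is good if and only if this number is maximal among the residue discs of $x$. So goodness is definable.

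For a coordinate $u$ on $x$ and a rational function $h$ on $Y$, consider the set of all points $(\bar u(Q),\bar h(Q))$ lying in $k^2$. Here $Q$ runs over the points of $Y^\circ(C)$ where the given denominator of $h$ does not vanish. Remove from this set all horizontal and vertical lines which meet it in an infinite set, and call the result $Z(u,h)$. This is definable.

Above almost all residue discs of $x$, the function $\bar h$ is constant on components, with the value of the reduction of $h$ at the corresponding direction. So, up to a finite set, $Z(u,h)$ is the union of the images under $(\tilde u,\tilde h)$ of the residue curves above $x$ on which $\tilde h$ is nonconstant. In particular, it is infinite if and only if such a residue curve exists. The same definition and remarks apply to functions on $R$ and on the line.

Let $\theta=(a,\rho,P,i,\beta_0,\beta_1)$ specify $u$ and $h\in\mathcal H$, and write $Z_\theta:=Z(u,h)$. For $\eta\in k^2$ we say that $(\theta,\eta)$ \emph{names} a class $\mu$ over $D$ if
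\[
D=\{\bar u=\eta_1\},\qquad t_P\notin D,\qquad\mu=\{Q\in Y_D^\circ\mid\bar h(Q)=\eta_2\}.
\]
We call $\theta$ a \emph{chart on $x$} if $Z_\theta$ is infinite and $(\theta,\eta)$ names a class for almost all $\eta\in Z_\theta$. This is a definable condition. The chart \emph{sees} a point $\xi$ above $x$ if $\tilde h_\xi$ is nonconstant.

\begin{lemma}\label{lem:charts}
\begin{enumerate}[(i)]
\item Every $\xi$ above $x$ is seen by a chart with any prescribed coordinate $u$.
\item A chart which sees $\xi$ names almost all directions at $\xi$.
\item For a chart $\theta$, the set $Z_\theta$ determines the genera of the points seen by $\theta$, and their numbers of directions above $\tilde u=0$ and $\tilde u=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost all residue discs are good. So $\theta$ is a chart if and only if it sees some point and $(\tilde u,\tilde h)$ is generically injective on the disjoint union of the residue curves it sees. This gives (ii), and (i) follows from Lemma \ref{lem:separate}. The union is then a purely inseparable cover of the normalization of the closure of $Z_\theta$, which proves (iii).
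\end{proof}

\subsection{Finding the tree}

\begin{proposition}\label{prop:tree}
There is a definable pair $(S,\Sigma)$ such that
\begin{enumerate}[(i)]
\item it is adapted to the kernel \eqref{eq:kernel}, for every $\sigma$ of positive degree fixing $b$;
\item every open disc $D$ which misses $S$ is good, and $\Lambda$ is constant on each component of the preimage of $D$ in $R^{\rm an}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct three finite sets of closed discs.

For a chart $\theta$ consider the set of discs carrying a chart $\theta'$ with $Z_{\theta'}=Z_\theta$. Let $\cD_\theta$ be this set if it is finite, and the empty set otherwise. Put $\Sigma_1:=\bigcup_\theta\cD_\theta$. It is definable by Lemma \ref{lem:discs} (i) and finite by Lemma \ref{lem:rigid}. By semistable reduction, only finitely many points of $Y^{\rm an}$ have positive genus or more than one direction above the upward direction. By Lemma \ref{lem:charts} (i) and (iii), their images lie in $\Sigma_1$.

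The relation $\Lambda(\mathbf r)=\Lambda(\mathbf r_0)$ is defined by some list of polynomials. Fix $\mathbf r_0$ and regard their quotients as functions of $\mathbf r$, on the components of $R$ where they are defined. Let $\mathcal B(\mathbf r_0)$ be the set of discs above which one of them has nonconstant reduction. It is finite, and definable by means of the sets $Z(u,h)$. Put
\[
\Sigma_2:=\bigcup_{\mathbf r_0}\ \bigcap_{\Lambda(\mathbf r_1)=\Lambda(\mathbf r_0)}\mathcal B(\mathbf r_1).
\]
This set is finite by Lemma \ref{lem:rigid}. Suppose that $\Lambda$ is not locally constant at a point $\zeta$ above $x$, and let $\Lambda(\mathbf r_0)$ be its value on some direction at $\zeta$. The set $\{\Lambda=\Lambda(\mathbf r_0)\}$ meets every neighborhood of $\zeta$ and contains none. So in any description of this set by polynomials, some quotient has nonconstant reduction at $\zeta$. Hence $x\in\Sigma_2$.

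Let $S$ consist of
\begin{itemize}
\item $0$ and the roots of $\Delta$;
\item the images of the finitely many points of $R^\circ(C)$ at which $\Lambda$ is not locally constant;
\item centers for the discs in $\Sigma_1\cup\Sigma_2$, given by Lemma \ref{lem:discs} (ii);
\item a finite set meeting all open discs which are not good, given by Lemma \ref{lem:discs} (iii).
\end{itemize}
Then (A1) and (ii) hold.

Finally, for each $a\in S$ repeat the definition of $\Sigma_1$, allowing only charts with center $a$. Let $\Sigma_3$ be the union of the resulting finite sets. The preimage in $Y^{\rm an}$ of the path from $a$ to $\infty$ is a finite graph. So only finitely many of its points have more than one direction above the direction towards $a$. By Lemma \ref{lem:charts}, their images lie in $\Sigma_3$.

Let $\Sigma$ consist of $\Sigma_1\cup\Sigma_2\cup\Sigma_3$, the unit disc, and the smallest disc containing $a$ and $a'$, for all $a\ne a'$ in $S$. Then (A2) and (A3) hold. Being definable, $S$ and $\Sigma$ are stable under every $\sigma$ which fixes $b$.
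\end{proof}

\subsection{Proof of Theorem \ref{thm:family}}

We apply Theorem \ref{thm:line} to this pair. The first sum in \eqref{eq:line} is a counting function by Remark \ref{rem:operations} (ii). It remains to treat the other two.

Set $\mathcal X:=\Sigma\cup\Sigma_{\rm mid}$. Let $\mathcal M$ be the set of classes $\mu$ over those residue discs $D(\mu)$ of discs $x\in\mathcal X$ which miss $S$. Put $\operatorname{sgn}\mu:=1$ if $x\in\Sigma$, and $\operatorname{sgn}\mu:=-1$ otherwise. For $\mu,\mu'\in\mathcal M$ with $D(\mu)=D(\mu')$ choose $c\in D(\mu)$, write $\mu_c$ for the fiber of $\mu$ above $c$, and set
\[
\Omega(\mu,\mu'):=\frac1{\#\mu_c}\sum_{Q\in\mu_c}\sum_{Q'\in\mu'_c}\Lambda(Q,Q').
\]
This is a function of $(z,w,w')$. It does not depend on $c$, by Proposition \ref{prop:tree} (ii). If $D(\mu)\ne D(\mu')$, set $\Omega(\mu,\mu'):=0$.

Take $c$ close to the boundary of the disc. Then a direction $\omega$ of $R$ above $(\mu,\mu')$ accounts for $\deg(\omega/p_1\omega)\cdot\#\mu_c$ of the pairs $(Q,Q')$. By the definition of $A$ and $E$ we obtain
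\begin{equation}\label{eq:sum}
\sum_{x\in\Sigma^\sigma}E(x)-\sum_{x\in\Sigma^\sigma_{\rm mid}}E(x)
=\sum_{\mu\in\mathcal M}\operatorname{sgn}\mu\sum_{z\in\FF_q^s}\sum_w\Omega(\mu,\sigma\mu)(z,w,w^q).
\end{equation}
To see that this is a counting function, we need coordinates on $\mathcal M$.

\emph{A finite set of charts.} Represent $\mathcal X$ by a finite definable set of pairs $(a,\rho)$. For each pair consider the points $c$ of the disc, with $\Delta(c)\neq0$, which have the following property. For every $Q$ above $c$ there is a chart $\theta$ with the given coordinate such that $(\bar u(Q),\bar h(Q))\in Z_\theta$ and $\bar h$ takes finitely many values above the residue disc of $c$. By Lemma \ref{lem:charts} (i) such $c$ exist. Using Corollary \ref{cor:QE} (iv), choose finitely many $c$, and then finitely many $\theta$ for each $Q$.

Every $\xi$ above a disc in $\mathcal X$ is seen by one of the chosen charts. Indeed, some direction at $\xi$ leads into a component, above the residue disc of $c$, which contains one of the points $Q$. If $\tilde h_\xi$ were constant, it would equal $\bar h(Q)$. Then $(\bar u(Q),\bar h(Q))$ would have been removed with a horizontal line.

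By Lemma \ref{lem:charts} (ii), only finitely many $\mu\in\mathcal M$ are left without a name. Choose finitely many points meeting their discs, by Lemma \ref{lem:discs} (iii). For a point $Q$ above one of these, and one of the chosen $\rho$, put $\theta:=(Q,\rho)$. We declare that $(\theta,0)$ names the class of $Q$ over the open disc with center $t(Q)$ and radius $|\rho|$.

Together with the chosen charts, these $\theta$ form a finite definable set, which we embed in a fixed power of $C$. From now on $\theta$ is taken from this set. Every $\mu\in\mathcal M$ has a finite number $n(\mu)\geq1$ of names. As $\theta$ and $\mu$ determine $\eta$, the number $n(\mu)$ is a step function. If $(\theta,\eta)$ names $\mu$, then $(\sigma\theta,\eta^q)$ names $\sigma\mu$.

\emph{An invariant coordinate on the discs.} The number of discs in $\mathcal X$ which contain $t$ is a step function of $t$. It is not locally constant at any $x\in\mathcal X$. So some quotient of its defining polynomials has nonconstant reduction at $x$. Let $U_x$ be the first such quotient. For a residue disc $D$ of $x$, let $z_0(D)$ be the value of $\bar U_x$ on $D$ if this is constant and finite, and $0$ otherwise. Then $D\mapsto z_0(D)$ is definable and has finite fibers. If $\sigma D=D$, then $z_0(D)\in\FF_q$.

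\emph{The new datum.} Define
\[
\lambda^*\big(b,\theta,\theta',(z_0,z),(\eta,w),(\eta',w')\big):=\frac{\operatorname{sgn}\mu}{n(\mu)}\;\Omega(\mu,\mu')(z,w,w')
\]
if $(\theta,\eta)$ and $(\theta',\eta')$ name classes $\mu,\mu'\in\mathcal M$ and $z_0=z_0(D(\mu))$. Otherwise let $\lambda^*$ be zero. This is a step function, and it satisfies (F1). Given $z_0$, there are finitely many possibilities for $\mu$ and $\mu'$, hence for $\eta$ and $\eta'$. So (F2) follows from (F2) for $\lambda$, applied to one point $c$ in each disc. By construction, $\varphi_{\lambda^*}(\sigma,b)$ is the right hand side of \eqref{eq:sum}. This completes the induction.\qed

\section{Counting over the residue field}\label{sec:residue}

From now on the running times are also allowed to be polynomial in $p$. Let $\lambda(y,y',z,w,w')$ be a counting datum with $m=0$ and $r=1$. From a description of the finite set in (F1) we get a squarefree $\Psi\in\ZZ[y]$ which vanishes at all $y,y'$ in the support. For roots $y,y'$ of $\Psi$, $j\geq1$ and $q=p^j$ put
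\begin{equation}\label{eq:Mj}
M_j(y,y'):=\sum_{z\in\FF_q^s}\sum_w\lambda(y,y',z,w,w^q).
\end{equation}
This depends only on the Galois orbit of $(y,y')$ over $\QQ_p$.

These orbits correspond to the primes above $p$ in the field factors of $\QQ[y,y']/(\Psi(y),\Psi(y'))$. The fields and the primes, with their valuations and residue fields, can be computed deterministically in polynomial time (\cite{Le}). We use this as our representation of the orbits.

\begin{proposition}\label{prop:count}
\begin{enumerate}[(i)]
\item $M_j(y,y')$ can be computed in time polynomial in $p$, $j$ and the size of $\lambda$.
\item The sequence $(M_j(y,y'))_{j\geq1}$ satisfies a linear recurrence with nonzero characteristic roots, whose order has a computable polynomial bound.
\end{enumerate}
\end{proposition}

\subsection{A normal form}

\begin{lemma}\label{lem:constructible}
A step function on $k^s$ can be written, in polynomial time, as a linear combination of indicator functions of closed subsets given by equations over $\FF_p$.
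\end{lemma}

\begin{proof}
It suffices to treat a definable set $A\subset k^s$. It is constructible and stable under Frobenius. We use induction on a bound $e$ for its dimension.

The pattern of a list over $\ZZ$ is constant on the dense open set where the reductions of the primitive parts of its nonzero members do not vanish. So we can decide whether a definable set is dense, and if it is not, we obtain a hypersurface containing it. Apply this to all projections of $A$ to $e+1$ coordinates. We get an explicit closed set of dimension $\le e$ containing $A$.

Decompose this set into irreducible components over $\FF_p$, which takes polynomial time for fixed $s$ (\cite{Ch}). Using projections to $e$ coordinates, find the union $A'$ of those components of dimension $e$ in which $A$ is dense. Then $1_A=1_{A'}+1_{A\smallsetminus A'}-1_{A'\smallsetminus A}$, and the last two sets have dimension $<e$.
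\end{proof}

The pairs $(z,w_i)$ and $(z,w_i')$ which occur in the support of $\lambda$ form a definable subset of $k^s\times k$ with finite fibers. Describe it by Lemma \ref{lem:constructible}. Each point of a fiber is a root of one of the resulting polynomials which does not vanish identically on that line. Partition $k^s$ according to the vanishing of their coefficients. On each piece, multiply the nonzero polynomials and append the inverse of the leading coefficient to $z$. So we may assume that all $w_i$ and $w'_i$ in the support are roots of a monic polynomial $G(z,\cdot)$ over $\FF_p[z]$.

Let $Z\to\AA^s$ be the finite flat scheme defined by $G(z,w_i)=0$ for all $i$. Let $\mult(w)$ be the multiplicity of $w$ in the fiber $Z_z$. This is a step function.

Fix an orbit of pairs $(y,y')$. It is a definable set. Choose an integral element of the corresponding number field whose residue $\beta$ generates the residue field $\FF_{p^f}$. Two pairs in the orbit with the same $\beta$ are conjugate under $I$, which acts trivially on $k$. So on this orbit $\lambda/\mult(w)$ is a step function of $(\beta,z,w,w')$. Apply Lemma \ref{lem:constructible} and substitute $\beta$. This reduces \eqref{eq:Mj} to sums of $\mult(w)$ over the points with $(z,w,w^q)\in A$, where $A\subset Z\times_{\AA^s}Z$ is given by equations $h_l=0$ over $\FF_{p^f}$.

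Let $\chi_l(z,T)$ be the characteristic polynomial of $h_l$ on the coordinate ring of $(Z\times_{\AA^s}Z)_{\FF_{p^f}}$, regarded as a free $\FF_p[z]$-module. Partition $k^s$ into the polynomially many sets on which $\chi_l=T^{a_l}\psi_l$, with fixed $a_l$ and $\psi_l(0)\ne0$, for all $l$. After appending the inverse of $\prod_l\psi_l(0)$ to $z$, such a set becomes a closed subscheme $U\subset\AA^s_{\FF_p}$. Let $p^c$ be the least power of $p$ exceeding the rank of the module. Then
\[
\mathsf e(z,w,w'):=\prod_l\big(\psi_l(h_l)/\psi_l(0)\big)^{p^c}
\]
is a polynomial. For every $z\in U(k)$ it restricts to the idempotent of $Z_z\times Z_z$ supported on $A$.

We conclude that $M_j(y,y')$ is a linear combination, independent of $j$, of polynomially many numbers
\begin{equation}\label{eq:cj}
c_j=\sum_{z\in U(\FF_q)}\ \sum_{\substack{w\in Z_z\\ \mathsf e(z,w,w^q)=1}}\mult(w).
\end{equation}

\subsection{Proof of Proposition \ref{prop:count}}

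(i) Let $\nu$ be the degree of $Z\to\AA^s$, and choose $M$ minimal with $p^M>\nu q^s$. It suffices to compute $c_j$ modulo $p^M$. Lift $G$ to a monic polynomial over $\ZZ$, and $\mathsf e$ to the Witt vectors of $\FF_{p^f}$. Replace each $z$ by its Teichm\"uller lift. Let $J\in\ZZ[T]$ have degree $<2M$, with $J\equiv0\bmod T^M$ and $J\equiv1\bmod(T-1)^M$.

In the coordinate ring of the lifted fiber $Z_z$, the element $\mathsf e(z,w,w^q)$ is idempotent modulo $p$. So $J(\mathsf e(z,w,w^q))$ is congruent modulo $p^M$ to an idempotent, and the trace of this idempotent is the inner sum in \eqref{eq:cj}. Write $J(\mathsf e)=\sum_{a,a'}e_{a,a'}(z)w^aw'^{a'}$. Then the inner sum is congruent to
\begin{equation}\label{eq:trace}
\sum_{a,a'}e_{a,a'}(z)\Tr_{Z_z}\big(w^a\,(w^{a'})^q\big).
\end{equation}

Consider the ring $(\ZZ/p^M)[z,w]/(G(z,w_i)^{2M})_i$. It is free of polynomial rank over $(\ZZ/p^M)[z]$, with a basis of monomials. Since $G(z^p,w_i^p)\equiv G(z,w_i)^p\bmod p$, the substitution $(z,w)\mapsto(z^p,w^p)$ is an endomorphism of this ring. Let $\Phi(z)$ be its matrix. Its $j$th iterate has the matrix $\Phi(z)\Phi(z^p)\cdots\Phi(z^{q/p})$. The coordinates of $w^{a'}$ and of the linear form $\Tr_{Z_z}(w^a\,\cdot\,)$ are polynomials in $z$, and $z^q=z$ at our points. So \eqref{eq:trace} equals
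\begin{equation}\label{eq:product}
\Tr\big(\Theta_0(z)\Phi(z)\Phi(z^p)\cdots\Phi(z^{q/p})\big)
\end{equation}
for an explicit matrix $\Theta_0$. The entries of $\Theta_0$ and $\Phi$ have polynomial degree.

Next we remove the condition $z\in U$. Let $g_1,\dots,g_c$ be equations for $U$, and choose $\gamma\in k$ of prime degree $>\max(c,j)$ over $\FF_p$. The norm $g\in\FF_p[z]$ of $\sum_ig_i\gamma^i$ has zero set $U(\FF_q)$ in $\FF_q^s$. After lifting $g$, the indicator function of this set is congruent modulo $p^M$ to
\[
1-J\Big(\prod_{i=0}^{j-1}g(z^{p^i})^{p-1}\Big).
\]
Expand $J$ into monomials. The monomial $T^l$ has the effect of replacing $\Phi$ by $g^{(p-1)l}\Phi$ in \eqref{eq:product}. After separating cases according to which coordinates vanish, it remains to sum an expression \eqref{eq:product} over $z\in\mu_{q-1}^s$.

This sum is $(q-1)^s$ times the sum of the coefficients of those $z^a$ for which $q-1$ divides all entries of $a$. The degree of \eqref{eq:product} is at most $\deg\Theta_0+q\deg\Phi$, so there are polynomially many such $a$. Fix one, and let $a_0,a_1,\dots$ be its vectors of digits in base $p$. Define $\Theta_{i+1}$ by requiring that $z^{a_i}\Theta_{i+1}(z^p)$ is the part of $\Theta_i(z)\Phi(z)$ with exponents congruent to $a_i$ modulo $p$. Then $\deg\Theta_i\le\max(\deg\Theta_0,\deg\Phi)$ for all $i$. The coefficient we want is that of $z^{\lfloor a/q\rfloor}$ in $\Tr\Theta_j$. This proves (i).

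(ii) Write $\varpi:Z_U\to U$ for the projection. Above $U_k$, the set $A$ is open and closed in $Z\times_{\AA^s}Z$, so it defines a finite flat correspondence. Pullback and trace give an endomorphism $\mathsf a$ of $\varpi_*\QQ_\ell$ on $U_k$. With the appropriate choice of direction, the inner sum in \eqref{eq:cj} is the trace of $\Frob^j\circ\,\mathsf a$ on the stalk at $z$. Apply the trace formula for Weil sheaves \cite[1.4.7]{WeilII} to the Frobenius structures $\Frob^j$ and $\Frob^j\circ(1+\ell\mathsf a)$, and subtract. We get
\[
c_j=\sum_i(-1)^i\Tr\big(\Frob^j\circ\,\mathsf a\mid H_c^i(Z_{U,k},\QQ_\ell)\big).
\]
So $(c_j)$ satisfies a recurrence with nonzero roots, of order at most the sum of the Betti numbers.

For a subscheme of $\AA^N$ given by $r$ equations of degree $\le D$, this sum is at most $6\cdot2^r(rD+3)^{N+1}$ (\cite{Ka}). Here $N$ is bounded. We may take $r=N+1$, since $N+1$ general linear combinations of the equations have the same zero set. This proves (ii).\qed

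\section{Euler factors and conductors}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:character}}

Decompose $\PP^n$ into affine spaces and regard $\alpha$ as a parameter. The embeddings $K_{\mathfrak p}\to C$ correspond to the roots $a$ of the minimal polynomial of $\alpha$ with $v(\pi(a))>0$. These form a finite definable set, and $\tau(X_{\mathfrak p},\sigma)$ is the sum of $\tau(X_a,\sigma)$ over the $a$ fixed by $\sigma$. By Theorem \ref{thm:family} and Remark \ref{rem:operations}, this is a counting function with $m=0$ and $r=1$. With $\Psi$ and $M_j$ as in \S\ref{sec:residue}, we obtain \eqref{eq:character} for all $\sigma$ of positive degree. The computation of $\Psi$ uses only \S\ref{sec:definable} and \S\ref{sec:counting}, where $p$ enters only as an integer in binary.

By Proposition \ref{prop:count} we can compute the minimal recurrence of each sequence $M_j(y,y')$ from polynomially many terms. Its roots are nonzero, so we can use it to extend the sequence to all $j\in\ZZ$.

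Let $\sigma\in W$ be arbitrary, and choose $\sigma_0\in W$ of positive degree fixing all roots of $\Psi$. Evaluate both sides of \eqref{eq:character} at $\sigma\sigma_0^i$. We obtain two sequences, indexed by $i\in\ZZ$, which satisfy linear recurrences with nonzero roots. They agree for large $i$, and hence for $i=0$.\qed

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:field}}

Let $V:=H^d((X_{\mathfrak p})_C,\QQ_\ell)$, the representation of $W$ induced from $V_{\mathfrak p}$. By our hypothesis, the other cohomology groups of $X$ vanish in odd degree and are $\QQ_\ell(-i)$ in degree $2i$. Therefore
\[
(-1)^d\Tr(\sigma^{-1}\mid V)=\tau(X_{\mathfrak p},\sigma)-\tau(\operatorname{Spec}K_{\mathfrak p},\sigma)\sum_{0\le i\le d,\ 2i\ne d}p^{i\deg\sigma}.
\]
Adjoin the conjugates of $\alpha$ to the roots of $\Psi$, and modify $M_j$ accordingly. Then
\begin{equation}\label{eq:V}
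\Tr(\sigma^{-1}\mid V)=\sum_yM_{\deg\sigma}(y,\sigma y).
\end{equation}
If $\sigma\in I$ fixes all roots of $\Psi$, then all powers of $\sigma$ have trace $\dim V$. So $\sigma$ is unipotent. This proves Corollary \ref{cor:field}.

\emph{Averages.} Let $\mathcal C\subset W$ be a coset of a closed subgroup of $I$, of degree $j$. The average of \eqref{eq:V} over $\mathcal C$ is
\begin{equation}\label{eq:coset}
\sum_y\frac1{\#\mathcal Cy}\sum_{y'\in\mathcal Cy}M_j(y,y').
\end{equation}
We need this for the cosets of $I$, and for the ramification groups $I^u$, $u>0$, in the upper numbering.

For a root $y$, compute $g\in\QQ[T]$ such that $g(y)$ generates the ring of integers of $\QQ_p(y)$ over $\ZZ_p$. Let $y',y''$ denote conjugates of $y$ over $\QQ_p$, and put $\partial(y,y'):=v(g(y')-g(y))$. There is an element of degree $j$ mapping $y$ to $y'$ if and only if $g(y')$ and $g(y)^{p^j}$ have the same residue. By the description of the upper numbering for extensions which need not be Galois \cite[Appendix]{De},
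\[
y'\in I^uy\iff\sum_{y''}\min\big(\partial(y,y''),\partial(y,y')\big)\geq u+1.
\]
Both criteria involve only pairs of roots. So we can evaluate \eqref{eq:coset} in polynomial time in both cases. As a function of $u$ it has polynomially many jumps, at explicit rational numbers. This gives
\[
\Sw(V)=\int_0^\infty\big(\dim V-\dim V^{I^u}\big)\,du.
\]

\emph{The Euler factor.} Let $V_0\subset V$ be the largest subspace on which $I$ acts unipotently. The average over the elements of degree $j$ is the trace of $\Frob^j$ on $V_0$, for any lift $\Frob$ of the geometric Frobenius. For $j=0$ this is $\dim V_0$, which is polynomially bounded by \cite{Ka}. Newton's identities now give
\[
D(T):=\det(1-T\Frob\mid V_0)\in\QQ[T].
\]
The reciprocal roots are Weil numbers. So by factoring over $\QQ$ we obtain $D=\prod_iD_i$, where $D_i$ belongs to the part $V_{0,i}$ of weight $i$ and $D_i(0)=1$.

Let $N$ be the monodromy operator. The weight-monodromy conjecture says that $N^i$ maps the part of $V$ of weight $d+i$ isomorphically onto the $(-i)$th twist of the part of weight $d-i$. It holds for smooth complete intersections by Scholze \cite[Theorem 9.6]{Sch}, and for surfaces by Rapoport--Zink \cite{RZ} together with de Jong \cite{dJ}. It implies that $N:V_{0,i}\to V_{0,i-2}(-1)$ is surjective for $i\le d$ and injective for $i>d$. Since $V^I$ is the kernel of $N$ on $V_0$, we get
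\[
\det(1-T\Frob\mid V^I)=\prod_{i\le d}\frac{D_i(T)}{D_{i-2}(pT)}.
\]
Together with $\Sw(V)$ this also gives the conductor exponent $a(V)$.

Finally, let $f$ be the residue degree of $K_{\mathfrak p}/\QQ_p$ and $\mathfrak d$ the valuation of its discriminant. The formulas for induced representations read
\[
\det(1-T\Frob\mid V^I)=L_{\mathfrak p}(X,T^f),\qquad a(V)=f\,a_{\mathfrak p}(X)+\mathfrak d\dim V_{\mathfrak p}.
\]
They determine $L_{\mathfrak p}(X,T)$ and $a_{\mathfrak p}(X)$, and Theorem \ref{thm:main} is proved.\qed

\section{An example}

We evaluate \eqref{eq:line} by hand for the affine cubic $X:y^2=t^3-2$ over $\QQ_2$, whose reduction is studied in \cite[\S6.1]{SW}. Here $Y$ is the projective curve and $\kappa$ is the indicator function of the diagonal.

Let $\pi^2=-2$, and put $\chi(\sigma):=\sigma(\pi)/\pi$. The substitution $t=-2u$, $y=\pi(2w+1)$ gives the equation $w^2+w=u^3$. Its reduction is an elliptic curve over $\FF_2$. We write $a_q$ for its trace of Frobenius over $\FF_q$.

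Let $S$ consist of $0$ and the cube roots of $2$. Let $\Sigma=\{x_0,x_1\}$, where $x_0$ and $x_1$ are the discs around $0$ of radii $|2|^{1/3}$ and $|2|$. The space $Y^{\rm an}$ is a tree. Its only point of positive genus lies above $x_1$, and the paths from the two points above $0$ meet there. So $(S,\Sigma)$ is adapted. Note that $x_1$ does not lie on the tree spanned by the branch points of $t$.

Suppose that $\sigma$ fixes $c$ of the cube roots. The points of $S$ contribute $c+1+\chi(\sigma)$. Above $x_0$ and above the midpoint $x_2$ of the edge from $x_1$ to $x_0$, the map of residue curves is purely inseparable. Hence $E(x_0)=q-1-c$ and $E(x_2)=q-1$.

Above $x_1$, the element $\sigma$ acts as the Frobenius of the elliptic curve, composed with $w\mapsto w+1$ if $\chi(\sigma)=-1$. Counting its fixed points with $u\ne0,\infty$, we find $E(x_1)=q-\chi(\sigma)a_q-1-\chi(\sigma)$. Altogether
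\[
\tau(X,\sigma)=q-\chi(\sigma)a_q.
\]
The cube roots of $2$ have cancelled, and the wild character $\chi$ comes from the vertex $x_1$. As $\chi$ has conductor exponent $3$, we conclude that $L_2(Y,T)=1$ and that the conductor exponent of $Y$ at $2$ is $6$.

\end{document}
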